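# A categorification of the Witten–Reshetikhin–Turaev invariants of homology spheres in all simply laced types

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a simply laced simple Lie algebra $\mathfrak g$ and an odd integer $p\ge 3$, we construct a finite-dimensional homology theory of rational homology 3-spheres. To a surface with a system of arcs we attach a strands category whose local pieces are KLR algebras, and we consider matrix factorizations of a power sum of degree $p$ over it. Arc slides lift to equivalences, and a handlebody determines an object. The homology is the morphism space between the two objects of a Heegaard splitting. For an integral homology sphere, and $p$ prime to the determinant of the Cartan matrix, its Euler characteristic is the Hennings invariant of the small quantum group, up to a root of unity. It therefore categorifies the Witten–Reshetikhin–Turaev invariant of $\mathfrak g$.

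## 1. Introduction

### 1.1. Background

Quantum groups give invariants of links and, at roots of unity, the Witten–Reshetikhin–Turaev (WRT) invariants of closed 3-manifolds [Wi, RT]. Crane and Frenkel [CF] proposed to lift these invariants to homology theories by categorifying the Hopf algebra. Webster [We] did this for links, using the KLR algebras [KL, Rou]. For closed 3-manifolds one also has to categorify the root of unity and prove invariance under handleslides. Khovanov and Qi [KQ] made the first step for $\mathfrak{sl}_2$ with $p$-differentials. To our knowledge, the literature contains no homology theory of arbitrary homology spheres whose Euler characteristic is the WRT invariant.

For $\mathfrak{sl}(1|1)$ the 3-manifold theory is Heegaard Floer homology [OS]. Tian [Ti] categorified the multiplication and comultiplication of $\mathbf U_T(\mathfrak{sl}(1|1))$ by categories of planar surfaces. These are modeled on the strands algebras of bordered Floer homology [LOT, Za]. The strands algebras of all surfaces can be glued from Khovanov's categorification [Kh] of the positive half [MR, SZ].

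This paper develops the corresponding theory for every simply laced $\mathfrak g$ and carries it through to closed 3-manifolds.

### 1.2. Main results

Fix a simply laced simple Lie algebra $\mathfrak g$ with root lattice $Q$, and an odd integer $p\ge3$. Let $\Bbbk=\overline{\mathbb F}_2$, and fix a homomorphism $\kappa:Q\to\Bbbk$ that vanishes on no root. *Bigraded* means $\mathbb Z\times\mathbb Z/2$-graded. For a $p$th root of unity $\xi$, put $\chi_\xi(V)=\sum(-1)^{\epsilon}\xi^{d}\dim V^{d,\epsilon}$.

**Theorem 1.1 (Surfaces and handlebodies).** *To an oriented surface $\Sigma$ with one boundary component we associate a triangulated category $\mathcal C(\Sigma)$. The mapping class group and the group $H_1(\Sigma;Q)$ act on it up to isomorphism and grading shift. A handlebody bounding the capped-off surface determines an object of $\mathcal C(\Sigma)$, up to grading shift and the action of $H_1(\Sigma;Q)$.*

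For a Heegaard splitting of $Y$ with objects $X_\alpha,X_\beta$, define
$$\mathcal H(Y,s)=H^*\operatorname{Hom}(X_\beta,\ s\cdot X_\alpha),\qquad s\in H_1(\Sigma;Q).$$
Up to shift, it depends only on the image of $s$ in $H_1(Y;Q)$.

**Theorem 1.2 (Invariance).** *Let $Y$ be an oriented rational homology sphere. The bigraded spaces $\mathcal H(Y,s)$ are finite-dimensional. Up to grading shifts and a translation of the index $s$, they are invariants of $Y$. We have $\mathcal H(S^3)=\Bbbk$, and connected sums go to tensor products.*

Write $\doteq$ for equality up to a factor $\pm\xi^a$.

**Theorem 1.3 (Categorification of the WRT invariants).** *Suppose that $p$ is prime to the determinant of the Cartan matrix, and let $\xi$ be a primitive $p$th root of unity. For every integral homology sphere $Y$,*
$$\chi_\xi(\mathcal H(Y))\doteq\psi_\xi^{\mathfrak g}(Y),$$
*where $\psi^{\mathfrak g}_\xi$ is the Hennings invariant [He] of the small quantum group $\mathfrak u_\xi(\mathfrak g)$.*

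On integral homology spheres, the Hennings invariant equals the WRT invariant of $\mathfrak g$ whenever both are defined. This is proved in [CKS] for $\mathfrak{sl}_2$ and in [CDGS] in general.

Our gradings are relative, and we work in characteristic 2. We do not construct maps for 4-dimensional cobordisms.

### 1.3. Motivation from bordered Floer homology

In [Ti], the relation $E^2=0$ says that two parallel strands give the zero object. One strand is therefore an integral of the positive half, and a Heegaard circle carries one strand.

We color the strands by simple roots, give them dots $x$, and impose the potential $\sum\kappa\,x^p$. The category of one arc then vanishes beyond the top weight of half of the small quantum group. In the top weight it is the category of vector spaces. A Heegaard circle carries the generator of this category. In a handleslide, all error terms overfill an arc and vanish.

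In rank one this vanishing is the basic property of colored $\mathfrak{sl}_{p-1}$ matrix factorizations [KR, Wu]. Strand algebras with KLR relations arise from Coulomb branches [ADLSZ], and Aganagic [Ag] discusses them for general surfaces. Our use of arc slides follows Zhan's treatment of bordered Floer homology [Zh]. The decategorified construction is of Kuperberg's type [Ku], and its slide formulas are of the kind studied in [MV]. For $\mathfrak{sl}_2$ there is also a model by configuration spaces [DM, An].

*The organization of the paper.*

- In Section 2 we define the strands category and find a basis.
- In Section 3 we construct the mapping class group action.
- In Section 4 we study matrix factorizations over KLR algebras.
- In Section 5 we construct the handlebody objects and prove invariance.
- In Section 6 we compute the Euler characteristic.

*Notation.* The simple roots are $\alpha_i$, with $(\alpha_i,\alpha_i)=2$, and $\operatorname{ht}$ is the height. Put
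$$N=p-1,\qquad \nu=N\sum_{\beta>0}\beta,\qquad q(t)=\tfrac12(t,t+\nu)=\tfrac12(t,t)+N\operatorname{ht}t .$$
A shift $\langle q(t)\rangle$ always includes the parity shift $\operatorname{ht}t$. A morphism of degree $d$ has degree $d+s'-s$ as a map $P\langle s\rangle\to P'\langle s'\rangle$.

## 2. The strands category $\mathcal N(Z)$

In Section 2.1 we define the category. In Section 2.2 we find a basis. In Section 2.3 we show that the category is determined by its associated graded. The ground field is $\mathbb F_2$ until Section 3.4.

### 2.1. Generators and relations

The KLR algebra $R(\mu)$ is the category whose objects are the words in the simple roots with sum $\mu$. It is generated by dots $x_r$ of degree 2 and crossings $\psi_r$ of degree $-(\alpha,\alpha')$, where $\alpha,\alpha'$ are the two colors. The relations are as follows.

- Distant generators commute, and so do dots.
- A dot passes through a crossing, with error term 1 if the colors are equal.
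- $\psi_r^2$ is $0$, $x_r+x_{r+1}$ or $1$ for equal, adjacent or orthogonal colors.
- The braid relation holds, with error term 1 on $(\alpha,\alpha',\alpha)$ for adjacent colors.

Reversing words is an automorphism, denoted by $\mathrm{rev}$.

Let $\Sigma$ have genus $g$, and fix $z\in\partial\Sigma$. A *basis* $Z$ is an isotopy class of $2g$ disjoint arcs, with ends in $\partial\Sigma\setminus z$, which cut $\Sigma$ into a disk. Number the ends $1,\dots,4g$ from bottom to top, and let $\bar u$ be the other end of the arc through $u$. The *gap* $u$ lies between the ends $u$ and $u+1$. Since $\partial \Sigma$ is connected, $\overline{u+1}\neq u$, and we never have both $v=\overline{u+1}$ and $u=\overline{v+1}$.

**Definition 2.1.** An object of $\mathcal N(Z)$ is a vector $h\in Q^{4g}$ with $\sum h_u=g\nu$, together with a word of weight $n_a=h_u+h_{\bar u}$ on each arc $a=\{u,\bar u\}$. The letters are called *strands*. They are ordered from bottom to top at $u$, and in the opposite order at $\bar u$.

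The morphisms are generated by $R(n)=\bigotimes_aR(n_a)$, which fixes $h$, and by elements $E_u$. The element $E_u$ takes the top strand at $u$ to the bottom of $u+1$, and transfers its color from $h_u$ to $h_{u+1}$. We impose the following relations whenever both sides are defined.

- (N1) $E_u$ commutes with dots and with crossings of strands it does not move. $E_u^2$ commutes with the crossing of the two strands it moves.
- (N2) $E_uE_v=E_vE_u$, unless $v=\overline{u+1}$ or $u=\overline{v+1}$.
- (N3) If $v=\overline{u+1}$, then $E_vE_u=0$ and $E_v\psi E_u=E_uE_v$. Here $\psi$ crosses the top two strands at $v$.

For a symmetric bilinear form $B$ on $Q$, put
$$\deg_B\psi=-B(\alpha,\alpha'),\qquad \deg_BE_u=B(\alpha,h_{\overline{u+1}}),$$
where $\alpha,\alpha'$ are the colors involved. Relations (N1)–(N3) are homogeneous for every $B$. The *degree* is $\deg_B$ for $B=(\,,)$, with dots of degree 2. The *length* is $\deg_B$ for $B=-\operatorname{ht}\otimes\operatorname{ht}$, with dots of length 0. The KLR error terms are shorter, so length defines a filtration. We write $\operatorname{gr}$ for the associated graded.

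We identify $H_1(\Sigma;Q)$ with the vectors $s\in Q^{4g}$ such that $s_{\bar u}=-s_u$. Such a vector acts by the *translation* $h\mapsto h+s$, which preserves degrees if it is combined with the shift
$$\Big\langle\sum_{u\le v}(s_u,h_v)\Big\rangle.\tag{1}$$

### 2.2. Reduced monomials and a basis

A *monomial* is a product of $E$'s and $\psi$'s. It is *legal* if no strand enters an arc at one end and next leaves it at the other. Each strand then has a *route*: it is stationary, or it moves from an end $s$ to an end $e>s$. The bijection from source strands to target strands, together with the routes, is the *diagram* of the monomial.

A *placement* puts every strand at a definite end at every moment. A moving strand follows its route. The stationary strands of an arc are all put at the same end, which may be either one. Two strands $j,l$ placed at opposite ends $u,\bar u$ form a *low pair* if $j$ is below $l$ at $u$. This condition is symmetric in $j$ and $l$.

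Let $m_u$ be the total color placed at $u$, and put $\eta=m-h$. Then $\eta$ is constant along the monomial, and $\eta_{\bar u}=-\eta_u$. Write $p_j$ for the position of the strand $j$. Identifying a strand with its color, put
$$U_B=\sum_{\text{low pairs}}B(j,l)+\sum_jB\Big(j,\sum_{v\le p_j}\eta_v\Big).$$
Then
$$\deg_B=U_B(\text{target})-U_B(\text{source})-{\sum}'B(j,l)-2{\sum}''B(j,l).\tag{2}$$
The first sum runs over the crossings of strands placed at the same end. The second runs over the crossings which create a low pair. For a crossing, (2) is clear. A strand $j$ entering at $v$ forms a low pair with every strand at $\bar v$, and destroys none. So $U_B$ grows by $B(j,m_{\bar v}+\eta_v)=B(j,h_{\bar v})$, which proves (2).

A *normal monomial* starts with a reduced permutation on each arc. Then, for $u=1,2,\dots$, it shuffles the block that has just arrived at $u$ into the strands already on that arc, and moves a top block across the gap $u$. Working backwards from the target shows that each diagram $D$ comes from exactly one legal normal monomial $w_D$, up to the choice of reduced expressions.

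In $w_D$ no pair crosses twice at the same end, and no crossing creates a low pair. This is clear for the shuffles. If an initial crossing involves strands at opposite ends, then one of them moves, and the pair is not low when the first of them leaves. By (2) we obtain the following criterion, for any placement.

> (R) A legal monomial has minimal length for its diagram, or is *reduced*, exactly when no pair crosses twice at the same end and no crossing creates a low pair.

**Proposition 2.2.** *The morphism spaces of $\mathcal N(Z)$ are free over the polynomials in the dots, with basis $\{w_D\}$. In $\operatorname{gr}\mathcal N(Z)$, a monomial equals $w_D$ if it is reduced with diagram $D$, and is zero otherwise.*

*Proof.* (1) *Spanning.* We use induction on length, which is bounded below in each morphism space. Modulo shorter terms, dots move freely and crossings satisfy the nil-Coxeter relations.

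For $v<u$ we have $E_vR(n)E_u\subset R\,E_u\,R\,E_v\,R$. Indeed, by (N1) an element of $R(n)$ passes one of the two $E$'s unless $v=\overline{u+1}$. In that case we decompose $R(n)$ into its two double cosets for the subalgebra fixing the top strand at $v$, and apply (N3).

So we may sort the $E$'s. Going backwards in time, write each intermediate permutation as a shuffle times a block permutation, and push the latter to earlier times by (N1). This gives a normal monomial.

Suppose it is illegal, so that a strand enters at $u$ and leaves at $\bar u$. Then so does the lowest strand $j$ entering at $u$. Every strand crossing $j$ on this arc also leaves at $\bar u$. We can postpone these crossings by braid moves and push them through the gap $\bar u$. Now the factor $E_{\bar u}$ which moves $j$ can be commuted backwards by (N1)–(N3) until it follows $E_{u-1}$. The product is zero.

(2) *Independence.* Fix a source object and label its strands. Put $z_{jl}=(x_j+x_l)^{-(j,l)/2}$, and take the vector space over $\mathbb F_2(x_j,z_{jl})$ with basis the diagrams out of this object. Define an action as follows.

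- A dot on $j$ acts by $x_j$.
- A crossing of $j,l$ acts by $z_{jl}$ times their exchange, plus the scalar $(x_j+x_l)^{-1}$ if their colors agree.
- $E_u$ extends the route of the top strand $j$ if this is legal, and gives zero otherwise. It also multiplies by $\prod_{l\ne j}z_{jl}^{-k_l}$, where $k_l$ counts the entries minus the exits of $l$ at $\overline{u+1}$.

The KLR relations hold, since on one arc this is the module induced from generic characters. In (N1)–(N3) both sides give the same diagram. The scalars agree because the relations are homogeneous for each pair of strands.

The element $w_D$ sends the identity diagram to a nonzero multiple of $D$ plus shorter diagrams, and so does any reduced monomial for $D$. Both claims follow. ∎

Thus the full subcategory at a fixed $h$ is $R(n)$. All other morphisms move weight upwards, and each $h$ has nonzero morphisms to and from only finitely many others. The category is connected. Polynomials which are symmetric in the dots of each color are central.

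### 2.3. Rigidity

**Lemma 2.3.** *(1) Let $\mathcal N'$ be a graded filtered category. Suppose that a graded isomorphism $\operatorname{gr}\mathcal N(Z)\cong\operatorname{gr}\mathcal N'$ is lifted to each $R(n)$. Then it lifts uniquely to a filtered isomorphism $\mathcal N(Z)\cong\mathcal N'$.*

*(2) An automorphism of $\mathcal N(Z)$ which fixes the objects and each $R(n)$ is the identity.*

*Proof.* (1) The element $E_u$ lies in the lowest nonzero filtration step of its morphism space, so it has a unique lift. The two sides of a relation then differ by a shorter element.

For the dot relations and (N2) there is no shorter monomial. For (N3) the only candidate is illegal. For the crossing relations in (N1), the only candidate is obtained by omitting the crossing. It exists only for equal colors, and then its degree is too large by 2. So the relations hold.

(2) By taking leading terms, the elements which commute with dots in the same way as $E_u$ are the polynomial multiples of $E_u$. The automorphism therefore multiplies $E_u$ by a unit of $\mathbb F_2$. ∎

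## 3. The categorical action of the mapping class group

Consider a gap $u$, with arcs $a\ni u$ and $b\ni u+1$, and put $y=\overline{u+1}$. The *slide* at $u$ replaces $a$ by the third side $c$ of the triangle spanned by $a$ and $b$. In the new basis $Z'$, the arc $c$ has the ends $\bar u$ and $y^+$, where $y^+$ lies just above $y$. Sections 3.1 and 3.2 lift slides to functors, Section 3.3 checks the relations, and Section 3.4 adds the potential.

### 3.1. Cubes

Take an object of $\mathcal N(Z)$ and *mark* a top block of strands at $u$. For a set $J$ of marked strands, form $P_J$ by moving $J$ to the bottom of $u+1$ in reversed order. Let $d_j:P_J\to P_{J\cup j}$ move $j$ across the gap, crossing exactly the marked strands that were originally above it.

By (R), $d_jd_l=d_ld_j$ in $\operatorname{gr}\mathcal N(Z)$. So $(\bigoplus P_J,\sum d_j)$ is a complex there. We call it a *cube* with *leading term* $P_\emptyset$, and we think of the marked strands as lying on $c$. We shift lengths so that each $d_j$ has length zero.

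Let $T,T'$ be cubes at the gap $u$. Suppose first that we compose diagrams without regard to length, and omit dots. Then $\operatorname{Hom}(T,T')$ is a sum, over bijections of strands, of tensor products of one-strand complexes. The true complex is the associated graded of this one, tensored with the polynomials. A one-strand complex is a sum of pieces of four kinds:

- (a) a single route;
- (b) $(s,u)\to(s,u+1)$, for a marked target strand;
- (b′) $(u+1,e)\to(u,e)$, for a marked source strand;
- (c) $1_a\oplus1_b\to(u,u+1)$, between marked strands.

Here $(u,u)=1_a$ and $(u+1,u+1)=1_b$ are stationary routes. We shall also use cubes at two different gaps from $a$ to $b$, when no other gap can be crossed. The description is the same, with (b) at the gap of $T'$, (b′) at the gap of $T$, and no piece (c).

**Lemma 3.1.** *A summand of $\operatorname{Hom}(T,T')$ with a factor (b) or (b′) is acyclic. Every other summand has cohomology of rank one, detected by the diagram in which all strands of kind (c) stay on $b$.*

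*Proof.* Filter by the source vertex, and fix it. Call a strand *active* if its target is marked and its route is $(s,u)$ or $(s,u+1)$ with $s\le u$. Suppose that there is an active strand, and let $j$ be the one which starts lowest. Filter by the target positions of the other strands. The remaining differential is composition with $d_j$.

Place the stationary strands of $a$ at $u$, and those of $b$ at $y$. A strand crossed by $d_j$ is either active or placed at the opposite end. In the first case it started above $j$ and has not yet crossed $j$. In the second case it forms a low pair with $j$. By (R) the composite is reduced, so the differential is an isomorphism.

A factor (b) gives an active strand at every source vertex. The case (b′) follows by reversing both time and the order of the ends. In the remaining summands, exactly one source vertex has no active strand. ∎

### 3.2. The slide functor

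Let $P'$ be an object of $\mathcal N(Z')$ with vector $h'$. Put the word of $c$ on $a$, keeping its order at $\bar u$, and mark all of it. For $P_J$ set
$$t=\operatorname{wt}J-h'_{y^+},\qquad h_u=-t,\quad h_{u+1}=h'_{u+1}+t,\quad h_y=h'_y+h'_{y^+},\tag{3}$$
and leave the other coordinates unchanged. Put $P_J$ in cohomological degree $\operatorname{ht}t$, and shift $\deg_B$ by
$$s_B=w_J-B(h'_y,t)+\tfrac12\big(B(t,t)-B(\alpha_i,\alpha_i)\operatorname{ht}t\big).\tag{4}$$
Here $w_J=\sum B(j,l)$, summed over $j\in J$ and the marked strands $l\notin J$ originally above $j$. With these shifts, $d_j$ has degree and length zero.

Write $K^b(Z)$ for the homotopy category of bounded complexes of shifted summands of objects of $\mathcal N(Z)$.

**Proposition 3.2.** *These cubes lift to complexes $T(P')$ over $\mathcal N(Z)$, and $P'\mapsto T(P')$ defines a graded equivalence $\Phi:K^b(Z')\to K^b(Z)$. It is linear over the symmetric polynomials and commutes with translations up to shift.*

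*Proof.* The pieces (a) and (c) correspond to the routes of $Z'$, compatibly with composition. So, by Lemma 3.1, the cohomology of $\operatorname{Hom}(T,T')$ is the associated graded of the category of diagrams of $Z'$, for some filtration.

To identify this filtration, take a placement for $Z'$. Put the strands at $y^+$ at $y$ instead; they form the set $J$. This is a placement for $Z$ with the same inversions. By (3), we have $t=\eta'_{y^+}$ and
$$\eta_u=t,\qquad \eta_{u+1}=\eta'_{u+1}-t,\qquad \eta_y=\eta'_y+t .$$
The low pairs on $c$ disappear, and no new ones arise. Hence
$$U_B=U'_B-w_J+B(h'_y+\eta'_y,t).$$
So $U_B+s_B-U'_B$ depends only on $\eta'$, which is constant along a diagram. By (2), each cohomology class has the degree and the length of the corresponding diagram of $Z'$. Its cohomological degree is zero, since $t$ is constant. The cohomology is therefore $\operatorname{gr}\mathcal N(Z')$.

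In particular $H^1$ and $H^2$ vanish. So the differential of a cube lifts to $\mathcal N(Z)$, one filtration step at a time, uniquely up to isomorphism. The morphism complexes between the lifts have cohomology only in degree zero, with associated graded $\operatorname{gr}\mathcal N(Z')$. For fixed $h'$, taking the component on the leading terms is an isomorphism onto $R(n)$, since it is so on $\operatorname{gr}$. Lemma 2.3(1) now identifies the cohomology with $\mathcal N(Z')$.

The complexes $T(P')$ generate, by induction on $\operatorname{ht} n_a$. So they give an equivalence. Linearity is read off on the leading terms. A translation changes the construction only in its gradings, and by connectedness only by a constant. ∎

### 3.3. The relations

Write $s_x$ for the slide which moves the end $x$, and keep the name $x$ for the moved end. Bene [Be] proved that any two bases are joined by slides, and that all relations follow from the ones below. Slides are listed in the order in which they are performed.

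- (T) If $x,x'$ are consecutive, then $(s_x,s_{\bar x'},s_{\bar x})$ is trivial.
- (C) Two slides commute if neither moves an end of the arc over which the other slides.
- (P) If $x,x',x''$ are consecutive, then $(s_x,s_{x'})=(s_{x'},s_x,s_x)$. If $x,x'$ and $\bar x',x''$ are consecutive, then $(s_{\bar x'},s_x)=(s_x,s_x,s_{\bar x'})$. In both cases three distinct arcs are involved.

**Proposition 3.3.** *The slide functors satisfy these relations, up to isomorphism and shift.*

*Proof.* By Lemma 2.3(2) and connectedness, it suffices to show that the composite around a relation fixes each object up to shift, compatibly with $R(n)$.

(1) *Relations (C) and (P).* Order the arcs so that each slide moves an arc over a later one, and order the vectors $(\operatorname{ht}n_a)$ lexicographically. Then each functor is unitriangular.

By (3), on leading terms the slide of $x$ over $x'$ adds $h_x$ to $h_{x'}$ and subtracts it from $h_{\bar x'}$. Its cohomological shift is $-\operatorname{ht}h_x$. These effects agree on the two sides of each relation.

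So the composite $\Psi$ sends $P$ to a complex which consists of $P$ in degree zero and lower objects. By induction, $\Psi$ fixes the lower objects. Hence $\Psi P$ has no morphisms of nonzero cohomological degree to or from them. The extreme terms of a minimal complex for $\Psi P$ must then lie in degree zero. Since $\operatorname{End}\Psi P=\operatorname{End}P$, we get $\Psi P\cong P$. (This is the standard argument for perverse equivalences [CR].)

(2) *Relation (T).* Fix $h$ up to moves across the gap $u$. The three functors respect this block. Consider three families of cubes in it:

- $\mathcal P^0$, with no marked strand;
- $\mathcal P^1$, with all strands of $a$ marked;
- $\mathcal P^2$, with $b$ empty in the leading term.

They all lift to $\mathcal N(Z)$ as before. The routes that survive in Lemma 3.1 are the identities and $a\to b$, $b\to c$, $c\to a$. So, for $r\in\mathbb Z/3$, an object of $\mathcal P^{r+1}$ maps to $\mathcal P^r$ in exactly one weight, and there the morphisms form the regular $R(n)$-module.

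Thus $\mathcal P^{r+1}$ is the collection left dual to $\mathcal P^r$. Each slide functor sends the generators to the left duals of the generators. The composite of three therefore sends them to the triple left dual of $\mathcal P^0$, which is $\mathcal P^0$.

The resulting automorphism of $R(n)$ is graded, filtered, and trivial on $\operatorname{gr}$. It is the identity, by the degree argument of Lemma 2.3(1). ∎

### 3.4. The category $\mathcal C(\Sigma)$

Extend scalars to $\Bbbk$, and let $W=\sum_j\kappa(j)\,x_j^p$. This is a central element of degree $2p$.

**Definition 3.4.** An object $X$ of $\mathcal C(Z)$ is a bigraded sum of summands of objects of $\mathcal N(Z)$, finite for each $h$. It is equipped with an odd endomorphism $\partial$ of degree $p$ such that $\partial^2=W$. Morphisms are arbitrary closed matrices, taken up to homotopy.

We attach to $X$ two objects of the homotopy category $\mathrm{MF}(R(n))$ of matrix factorizations of $W$. The *block* $X_h$ is the part of $X$ at $h$, with the diagonal part of $\partial$. The *value* $X(h)$ is the module of morphisms into $X$ from the objects at $h$.

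By homological perturbation, we may replace the blocks by homotopy equivalent ones. The perturbation series are finite, because the other components of $\partial$ strictly raise $h$. In particular, $X\simeq0$ if all its blocks are contractible.

**Lemma 3.5.** *A composite $\Phi$ of slide functors induces an equivalence $\mathcal C(Z')\to\mathcal C(Z)$. This is compatible with composition and with filtrations by subobjects.*

*Proof.* Replace each summand of $X$ by its complex, and convert cohomological degree $k$ into the shift $(pk,k)$. We look for a differential $d+\partial_0+\partial_{-1}+\cdots$, where $\partial_0$ is a chain map lifting $\partial$ and $\partial_{-r}$ has cohomological degree $-r$. It is found inductively, since the morphism complexes have no negative cohomology. The construction stops, since their cohomological degrees are uniformly bounded. It can be made to respect any filtration of $X$.

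Filtering by cohomological degree shows that the cohomology of morphism complexes is unchanged. So the result is unique up to canonical isomorphism, and we get a fully faithful functor. Performing the construction twice gives an instance of it for the composite. The functors are equivalences by (T). ∎

By Proposition 3.3, the categories $\mathcal C(Z)$ are identified with a single category $\mathcal C(\Sigma)$. The mapping class group acts on it by changing the basis. For later use, the total shift of a leading term is
$$q(-h'_{y^+})+(h'_y,h'_{y^+}).\tag{5}$$

## 4. Matrix factorizations over KLR algebras

In Section 4.1 we recall the standard modules. In Section 4.2 we find the top weight. In Section 4.3 we compute the morphisms that go around a loop.

### 4.1. Standard modules

Fix a convex order on the positive roots. A *partition* $\sigma$ of $\mu$ is an expression $\mu=\sum\sigma_\beta\beta$ with $\sigma_\beta\ge0$. Put
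$$|\sigma|=\sum\sigma_\beta,\qquad d(\sigma)=\sum\sigma_\beta(\operatorname{ht}\beta-1),\qquad e(\sigma)=\sum_{\beta<\gamma}\sigma_\beta\sigma_\gamma(\beta,\gamma).$$
If $\beta=w\alpha_i$ for the corresponding initial segment $w$ of the longest element, then the roots before $\beta$ sum to $\rho-w\rho$. Hence
$$\sum_{\gamma<\beta}(\beta,\gamma)=\sum_{\gamma>\beta}(\beta,\gamma)=\operatorname{ht}\beta-1.\tag{6}$$

Let $\Lambda_\sigma$ be the tensor product of the rings of symmetric polynomials in $\sigma_\beta$ variables. The standard module $\Delta(\sigma)$ is the induction product of the divided power root modules $\Delta(\beta^{\sigma_\beta})$ in the fixed order. Let $\nabla(\sigma)$ be their product in the opposite order. It is a flat deformation over $\Lambda_\sigma$ of the proper costandard module.

Write $\tau\le\sigma$ if they are equal, or if $\tau$ has the smaller multiplicity at both the first and the last root where they differ. The following facts hold over any field [BKM, Kl, LV].

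- **(K1)** $R(\mu)$ has finite global dimension and is finite and free over its center. The module $\Delta(\sigma)$ is free over $\operatorname{End}\Delta(\sigma)=\Lambda_\sigma$. The $\Delta(\sigma)$ give a semiorthogonal decomposition of $D^b(R(\mu))$ into the categories $D^b(\Lambda_\sigma)$. The $\nabla(\sigma)$ give the dual one: $\operatorname{RHom}(\Delta(\sigma),\nabla(\tau))=0$ for $\sigma\ne\tau$.
- **(K2)** Let $V$ be a product of modules $\Delta(\beta^m)$ in any order, with total partition $\sigma$. Its composition factors have labels $\tau\le\sigma$. Hence so do its components in both decompositions. The module $\operatorname{RHom}(\Delta(\sigma),V)$ is free of rank one over the endomorphisms of the factors. The degree of its generator is a sum over pairs of factors $\Delta(\beta^m)$, $\Delta(\gamma^{m'})$. A pair in the wrong order contributes $-mm'(\beta,\gamma)$, and a pair with $\beta=\gamma$ contributes $-mm'$.
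- **(K3)** $\operatorname{Hom}(\operatorname{Res}_{\mu,\mu'}X,M\boxtimes M')=\operatorname{Hom}(X,M'\circ M)\langle(\mu,\mu')\rangle$.

The rank and degree in (K2) are read off from the leading term of the straightening relations for the PBW basis.

We normalize $\operatorname{End}\Delta(\beta)=\Bbbk[x]$ so that every dot has the single eigenvalue $x$. This is possible. Two distinct eigenvalues would give $\beta=\mu+\mu'$ with both $\operatorname{Res}_{\mu,\mu'}\Delta(\beta)$ and $\operatorname{Res}_{\mu',\mu}\Delta(\beta)$ nonzero, against cuspidality. So $W$ acts on $\Delta(\sigma)$ as $\sum_\beta\kappa(\beta)\sum_kx_{\beta,k}^p$. Comparing central characters shows that in (K2) the ring $\Lambda_\sigma$ acts through the usual inclusion of symmetric polynomials.

**Lemma 4.1.** *$\operatorname{RHom}(\nabla(\sigma)^{\rm rev},\Delta(\tau))$ vanishes for $\sigma\neq\tau$. For $\sigma=\tau$ it is $\Lambda_\sigma$, generated in cohomological degree $d(\sigma)$ and degree $-d(\sigma)$.*

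*Proof.* Let $C$ be the center of $R(\mu)$, where $\mu=\sum\mu_i\alpha_i$. Define $\operatorname{tr}:R(\mu)\to C$ by taking the coefficient of the longest permutation and applying the longest Demazure operator in each color. This form is nondegenerate by triangularity. One checks on the generators that it is a trace twisted by $\mathrm{rev}$. Its degree is
$$d_0=\tfrac12(\mu,\mu)-\operatorname{ht}\mu-\sum\mu_i(\mu_i-1).$$
Therefore
$$\operatorname{RHom}(M^{\rm rev},M')=\operatorname{RHom}_C(\operatorname{RHom}(M',M),C)\langle-d_0\rangle.$$
By (K2), $\operatorname{RHom}(\Delta(\sigma),\nabla(\sigma))=\Lambda_\sigma\langle-e(\sigma)\rangle$. The polynomial ring $\Lambda_\sigma$ is finite over $C$, of codimension $d(\sigma)$. Its dual is generated in degree $\sum\sigma_\beta(\sigma_\beta+1)-\sum\mu_i(\mu_i+1)$. Since $\frac12(\mu,\mu)=\sum\sigma_\beta^2+e(\sigma)$, the degrees add up to $-d(\sigma)$. ∎

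### 4.2. The top weight

The decompositions in (K1) are linear over the center. So they induce decompositions of $\mathrm{MF}(R(\mu))$ into the categories $\mathrm{MF}(\Lambda_\sigma)$, and the components are detected by the dual collection. The same holds for tensor products of such algebras and polynomial rings. Let $\pi$ be the partition of $\nu$ with all multiplicities $N$.

**Lemma 4.2.** *(1) The component $\sigma$ vanishes if some $\sigma_\beta>N$, also in the presence of further tensor factors. In particular $\mathrm{MF}(R(\mu))=0$ if $\operatorname{ht}\mu\ge\operatorname{ht}\nu$ and $\mu\ne\nu$.*

*(2) $\mathrm{MF}(R(\nu))$ is equivalent to bigraded vector spaces, with generator $\mathbf I=\Delta(\pi)\otimes_{\Lambda_\pi}\mathbf K$ for a Koszul factorization $\mathbf K$.*

*(3) An object of $\mathrm{MF}(R(n))$ vanishes if its restriction to the polynomial ring of every word is contractible.*

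*Proof.* By Newton's formula, the $p$th power sum equals $e_p+\sum_{i\le N/2}e_ie_{p-i}$ modulo 2, plus products of at least three of the $e_i$.

(1) With at least $p$ variables, $\partial W/\partial e_p$ is a unit. Differentiating $\partial^2=W$ gives a contraction.

(2) With $N$ variables, each monomial of the power sum contains some $e_i$ with $i\le N/2$. So the power sum is $\sum_{i\le N/2}e_ie'_i$ for a system of polynomial generators $e_i,e'_i$. Now apply Knörrer periodicity and (1).

(3) The object is acyclic after pairing with the modules induced from the residue fields of the polynomial rings. These generate all finite-dimensional modules as a thick subcategory, by finite global dimension. So the object is acyclic after pairing with every simple module, and its minimal model is zero. ∎

Since $\mathrm{rev}$ is an involution, $\mathbf I^{\rm rev}\cong\mathbf I$ up to parity.

**Lemma 4.3.** *Let $\sigma+\sigma'$ be a partition of $\nu$ different from $\pi$. Then $(\Delta(\sigma)\circ\nabla(\sigma'))\otimes M\simeq0$ for every $M\in\mathrm{MF}(\Lambda_\sigma\otimes\Lambda_{\sigma'})$.*

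*Proof.* Let $\beta$ be the last root with $\sigma_\beta+\sigma'_\beta\ne N$. If this number is less than $N$, then $\pi\not\le\sigma+\sigma'$. So the component $\pi$ vanishes by (K2).

Suppose it exceeds $N$. The factors with roots $\ge\beta$ are adjacent in the product. By (K2), the components of their product involve only roots $\ge\beta$. By comparing heights, each of these components has a multiplicity greater than $N$. Now apply Lemma 4.2(1). ∎

### 4.3. Morphisms around a loop

Put $L_\mu=\operatorname{Hom}\big(\mathbf I,\operatorname{Ind}\,(1\boxtimes\mathrm{rev})\operatorname{Res}_{\nu-\mu,\mu}\mathbf I\big)$.

**Proposition 4.4.** *The complex $L_\mu$ has a filtration indexed by the partitions $\sigma$ of $\mu$ with all $\sigma_\beta\le N$. Put $\sigma'=\pi-\sigma$ and $\sigma\cdot\sigma'=\sum\sigma_\beta\sigma'_\beta$. The piece $\sigma$ has cohomology $\bigotimes_\beta H^*(\mathrm{Gr}(\sigma_\beta,N))$, starting in degree*
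$$e(\sigma)-2\,\sigma\cdot\sigma'-Nd(\sigma).$$
*For $\mu=\alpha_i$, the lowest class corresponds under (K3) to an isomorphism between the restrictions of $\mathbf I$ which remove $\alpha_i$ at the two ends of the word.*

*Proof.* Decompose $\operatorname{Res}\mathbf I$ along the modules $\Delta(\sigma')\boxtimes\nabla(\sigma)^{\rm rev}$, for all pairs of partitions. By Lemma 4.1, the dual modules are $\nabla(\sigma')\boxtimes\Delta(\sigma)$, and the pairing has total degree $Nd(\sigma)-e(\sigma')$.

By (K3) and Lemma 4.3, only the pairs with $\sigma+\sigma'=\pi$ occur. For these, (K2) and (6) show that $\operatorname{Hom}(\Delta(\pi),\Delta(\sigma)\circ\nabla(\sigma'))$ has rank one and starts in degree $-\sigma\cdot\sigma'-Nd(\sigma')$. So the component of $\operatorname{Res}\mathbf I$ is the pullback of $\mathbf K$ to $\Lambda_{\sigma'}\otimes\Lambda_\sigma$, with the shift
$$Nd(\sigma)-e(\sigma')+\sigma\cdot\sigma'+Nd(\sigma')-(\mu,\nu-\mu)=e(\sigma)-\sigma\cdot\sigma'.$$
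Here we used $e(\sigma')=Nd(\pi)-2Nd(\sigma)+e(\sigma)$, which follows from (6).

Applying $\operatorname{Ind}(1\boxtimes\mathrm{rev})$ turns the module into $\Delta(\sigma')\circ\nabla(\sigma)$. Its component $\pi$ starts in degree $-\sigma\cdot\sigma'-Nd(\sigma)$. Finally, $\operatorname{End}\mathbf K\simeq\Bbbk$ leaves $(\Lambda_{\sigma'}\otimes\Lambda_\sigma)\otimes_{\Lambda_\pi}\Bbbk$, which is the cohomology of the Grassmannians.

The weight $\nu-\alpha_i$ has only one nonzero component. By (K2) and (K3), both restrictions of $\mathbf I$ are the pullback of $\mathbf K$ in it, up to shift. Its endomorphism algebra is $\Bbbk[x]/x^N$, whose lowest class is the identity. ∎

## 5. The handlebody objects and the homology of a 3-manifold

In Section 5.1 we attach an object to a system of arcs. In Section 5.2 we show that it depends only on the handlebody. In Section 5.3 we prove Theorem 1.2.

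### 5.1. The object of a tethered system

A *tethered system* $S$ consists of disjoint arcs $\gamma_1,\dots,\gamma_g$ with ends $u_1<\bar u_1<u_2<\bar u_2<\cdots$, which close up along $\partial\Sigma\setminus z$ to a cut system. Equivalently, it is a cut system with disjoint paths, the *tethers*, from the boundary to the curves.

Choose a basis containing $S$. For $t\in Q^g$, let $h^t$ have the value $\nu-t_r$ at $u_r$, the value $t_r$ at $\bar u_r$, and zero elsewhere. Let $G_t$ be the object $\mathbf I^{\boxtimes g}\langle\sum q(t_r)\rangle$ at $h^t$.

**Lemma 5.1.** *Let $\mu\in Q^g$ be nonnegative, of total height $k$, and let $V=H^*\operatorname{Hom}(G_t,G_{t+\mu})$.*

- *If $k=1$, then $V$ starts in degree $p$, with one odd class $\theta_{r,i}$.*
- *If $k=2$, then $V$ lies in degrees $\ge2p$. Its part of degree $2p$ has dimension at most one, and vanishes if $\mu$ is twice a simple root.*
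- *If $k\ge3$, then $V$ lies in degrees $>2p$.*

*Proof.* By Proposition 2.2, the morphism complex is a shift of $\bigotimes_rL_{\mu_r}$. Indeed, a block which moves from $u_r$ to $\bar u_r$ returns to $\gamma_r$ in reversed order. For one loop the shift is
$$(\mu,\nu-t-\mu)+q(t+\mu)-q(t)=3N\operatorname{ht}\mu-\tfrac12(\mu,\mu).$$
By Proposition 4.4, the piece $\sigma$ therefore starts in degree
$$p|\sigma|+\sum\sigma_\beta(\sigma_\beta-1)+2Nd(\sigma).$$
The lemma follows, since $2N>p$. ∎

An object with blocks $G_t$ is a twisted complex over a minimal $A_\infty$ model of the category of the $G_t$. By Lemma 5.1, its differential is a linear combination of the classes $\theta_{r,i}$.

**Lemma 5.2.** *Fix $r$ and $i$. Let $X$ be a twisted complex on the $G_t$ in which only $t_r$ varies, over a coset of $\mathbb Z\alpha_i$ or of $Q$. Suppose that all coefficients of $\theta_{r,i}$ are nonzero. Let $h$ differ from $h^t$ only by moves across gaps between $u_r$ and $\bar u_r$. Then the restriction of $X(h)$ which splits off $\alpha_i$ at the bottom of $u_r$ is contractible.*

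*If the hypothesis holds for all $i$ and $h$ has a strand on $\gamma_r$, then $X(h)$ is contractible.*

*Proof.* In the subcategory of such $h$, no strand enters at $u_r$ or leaves at $\bar u_r$. So adding a strand of color $\alpha_i$ at the bottom of $u_r$ is a functor. Let $\mathsf R$ be restriction along it.

In a diagram with target $h^t$, the new strand is either stationary or goes around the loop. By (R), its motion can be performed last. So $\mathsf RG_t$ is again projective. It has two blocks: the restrictions of $G_t$ which remove $\alpha_i$ at the bottom of $u_r$, and at the bottom of $\bar u_r$.

The first block of $\mathsf RG_t$ and the second block of $\mathsf RG_{t+\alpha_i}$ lie at the same vector. The map that $\theta_{r,i}$ induces between them is the term in which the new strand crosses all the others. This is the adjoint of $\theta_{r,i}$ under (K3), so it is an isomorphism by Proposition 4.4. Thus all blocks of $\mathsf RX$ are contractible, and $\mathsf RX\simeq0$. The last claim follows from Lemma 4.2(3). ∎

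**Proposition 5.3.** *Up to isomorphism there is a unique object $X_S$ with blocks $G_t$, $t\in Q^g$, in which all coefficients of the $\theta_{r,i}$ are nonzero. It is the only object with these blocks that is indecomposable and invariant, up to shift, under the translations along the cut system.*

*Proof.* We first show that $\theta_{r,i}\theta_{r',j}\ne0$ for $(r,i)\ne(r',j)$. This is clear if $r\neq r'$.

Let $r=r'$. By Lemma 5.1, the classes $\theta_{r,i}$ alone define a twisted complex $X$ along $\mathbb Z\alpha_i$. By Lemma 5.2, objects induced from a bottom strand $\alpha_i$ have no maps to $X$. The object $\operatorname{Ind}\operatorname{Res}_{\alpha_i,\nu-\alpha_i}\mathbf I$ is nonzero, so it has $\mathbf I$ as a summand. Hence $\operatorname{Hom}(G_t,X)\simeq0$ whenever $t$ differs from the indices of $X$ only in $t_r$. If $\theta_{r,i}\theta_{r,j}$ were zero, then $\theta_{r,j}$ would be a nonzero class there.

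So any two distinct $\theta$'s commute up to a nonzero scalar, which is independent of $t$. By Lemma 5.1, the Maurer–Cartan equation consists of one equation for each square of the lattice $Q^g$. Ordered products of powers of these scalars solve it. The ratio of two nowhere zero solutions is a 1-cocycle on the lattice, hence a coboundary. This proves existence and uniqueness.

The object is translation invariant by uniqueness, and indecomposable because the lattice is connected. Conversely, in a translation invariant object, a coefficient of $\theta_{r,i}$ that vanishes once vanishes everywhere. The object then splits. ∎

The two properties in Proposition 5.3 are preserved by the slide functors. To recognize $X_S$, it is therefore enough to compute blocks.

### 5.2. Changes of tethers and handleslides

Two bases containing a given set of arcs are joined by slides that do not move these arcs. Indeed, the triangulations containing the arcs are connected by flips, and an exchange of one arc within a triangulation is a sequence of slides of that arc.

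Suppose that all vectors $h$ of an object vanish off the given arcs. By (3) and (4), these slides do not change its blocks. In particular, $X_S\in\mathcal C(\Sigma)$ is independent of the basis.

Now let $b$ be an arc disjoint from $S$, with exactly one end between the ends of some $\gamma\in S$. Let $\gamma'$ be obtained by sliding both ends of $\gamma$ along $b$. There are two cases.

1. The other end of $b$ lies outside all intervals $[u_r,\bar u_r]$. Replacing $\gamma$ by $\gamma'$ gives a tethered system $S'$ for the same cut system.
2. The other end lies between the ends of another arc of $S$, say $\gamma_1$. Replace $\gamma$ by $\gamma'$, and slide the lower end of $\gamma_1$ over $\gamma'$. This gives a tethered system $S'$ whose cut system differs by a handleslide.

**Proposition 5.4.** *In both cases $X_S\cong X_{S'}$, up to shift and translation.*

*Proof.* The arcs $\gamma,\gamma'$ cut out an annulus, which is triangulated by $b$ and another arc $a$. Choose a basis $Z$ containing $S\setminus\gamma$, $a$ and $b$, in which there are two gaps from $a$ to $b$. The slide at one gap replaces $a$ by $\gamma$. The slide at the other replaces $a$ by $\gamma'$.

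(1) *The support.* Filter $X_S$ by the positions $t_r$ of the arcs other than $\gamma$, and let $X$ be a graded piece. We compare two families of cubes in $Z$. The family $\mathcal P^1$ at the first gap represents the basis with $\gamma,b$. The family $\mathcal P^2$ at the second gap represents the basis with $\gamma',a$.

By Lemma 3.1, the only routes from the first family to the second are $\gamma\to a$ and $b\to\gamma'$. So the families are dual. The filtration argument of Lemma 3.5 then shows that the values of $X$ in the first basis compute its blocks in the second, word by word.

By Lemmas 5.2 and 4.2(3), the blocks with a strand on $a$ vanish. Thus $X_S$ has strands only on $\gamma'$ and $S\setminus\gamma$. By Lemma 4.2(1), each of these arcs has weight $\nu$. We may now use the basis with $\gamma',b$.

(2) *The shifts.* In $Z$, a block with $b$ empty receives only a leading term from either slide. Let $t$ be the position of $\gamma$. By (5), this block is $\mathbf I^{\boxtimes g}$ with shift $q(t)+q(-t)=(t,t)$. Here and below we omit constants and the terms of the other arcs.

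In the basis with $\gamma',b$, the corresponding block has the values $(\nu-w,w)$ on $\gamma'$, where $w=\nu-t$. It has the value $-\nu$ at the end of $b$ inside $\gamma'$, and $\nu$ at the other end. By (5) its shift is
$$(t,t)-q(-w)+(\nu,w)=q(w)-(\nu,w)+\text{const}.$$
Translate so that the values on $b$ vanish. By (1), this adds $(\nu,w)$ in case 1, and $(\nu,w)+(\nu,t_1)$ in case 2. This proves case 1.

(3) *The handleslide.* In case 2 we now have nested arcs with values $(\nu-t_1,\nu-w,w,t_1)$, and the shift is $q(t_1)+(\nu,t_1)+q(w)$. Change the other arcs so that the two lower ends are consecutive, and slide.

By (T), the inverse of the slide functor involves only the arcs of the triangle. So in the new basis all strands lie on $S'$, and each arc of $S'$ has weight $\nu$. The terms of a cube other than the leading one overfill $\gamma'$, so they contribute nothing to the blocks.

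By (3), a block with values $(\nu-w',w',\nu-t_1,t_1)$ has its leading term at $w=w'+\nu-t_1$. By (5), its shift is
$$q(t_1)+(\nu,t_1)+q(w'+\nu-t_1)-q(t_1-\nu)-(w',\nu-t_1)=q(t_1)+q(w')+\text{const}.$$
These are the blocks of $X_{S'}$. ∎

*Proof of Theorem 1.1.* The category and the actions were constructed in Sections 2 and 3. It remains to show that $X_S$ depends only on the handlebody.

Case 1 replaces a tether by a disjoint tether to the other side of the same curve. Two disjoint tethers to the same side are both disjoint from some tether to the other side. Any two systems of tethers are joined by such replacements: perform surgery at the intersection point nearest to the boundary, and induct. So $X_S$ depends only on the cut system.

Two cut systems of a handlebody are related by isotopies and handleslides in $\Sigma$ [OS, Section 7]. Every handleslide is an instance of case 2. To see this, tether the two curves from outside the pair of pants, and let $b$ follow the two tethers and the sliding arc. ∎

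### 5.3. Invariance

*Proof of Theorem 1.2.* The vectors $h$ occurring in $X_\alpha$ and $X_\beta$ lie within a bounded distance of the lattices spanned by the two cut systems. For a rational homology sphere these lattices meet only in zero. So only finitely many pairs of blocks contribute.

Use a basis adapted to $\alpha$. The cohomology of each contribution is finitely generated over the symmetric polynomials. Those of positive degree act by zero, since $\operatorname{End}G_t\simeq\Bbbk$. Hence $\mathcal H(Y,s)$ is finite-dimensional.

For a boundary connected sum, put one basis above the other. The total weight of each part is fixed, so no strand passes between them. The relevant subcategory is a tensor product, by Proposition 2.2. The slide functors and the objects $X_S$ respect this decomposition, by their uniqueness. This gives the connected sum formula.

For the genus one splitting of $S^3$, put $\alpha$ on the arc $\{1,3\}$ and $\beta$ on the arc $\{2,4\}$. The only route from the second arc to the first is $(2,3)$. So exactly one pair of blocks contributes, and it gives $\operatorname{End}\mathbf I\simeq\Bbbk$. Thus $\mathcal H$ is unchanged by stabilization, and the Reidemeister–Singer theorem finishes the proof. ∎

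## 6. The categorification of the WRT invariants

In Section 6.1 we decategorify the slides, and in Section 6.2 the handlebodies. In Section 6.3 we identify the result. Let $p$ and $\xi$ be as in Theorem 1.3, and let $\mathfrak u=\mathfrak u_\xi(\mathfrak g)$.

Reversing the braiding, replacing $\xi$ by $\xi^{-1}$, and reversing the orientation of $Y$ all have the same effect on the Hennings invariant. Of the two rules for orienting $Y$ from its Heegaard diagram, we use the one for which the argument below gives $\psi^{\mathfrak g}_\xi(Y)$.

### 6.1. The Borel subalgebra

A matrix factorization over $R(\mu)$ has a class $\sum(-1)^\epsilon\xi^d[P]$ in the Grothendieck group of $R(\mu)$, specialized at $\xi$. This class is a homotopy invariant, since $\xi^p=1$.

By [KL], these groups form half of the quantum group with divided powers. The words span the small part $\mathfrak u^-$. The class $I$ of $\mathbf I$ is a nonzero multiple of the PBW element $[\Delta(\pi)]$, so it spans the top degree of $\mathfrak u^-$.

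Write $[x;\lambda,\lambda']$ for a class $x$ on an arc, read from an end $u$ with $h_u=\lambda$ and $h_{\bar u}=\lambda'$. Put $f(t)=(-1)^{\operatorname{ht}t}\xi^{q(t)}$, and define
$$[x;\lambda,\lambda']\,[x';\mu,\mu']=\xi^{-(\lambda,\mu')}[xx';\lambda+\mu,\lambda'+\mu'],$$
$$K_\lambda=f(\lambda)[1;\lambda,-\lambda],\qquad F_i=[\alpha_i;0,\alpha_i].$$
Then $K_\lambda K_\mu=K_{\lambda+\mu}$ and $K_\lambda F_i=\xi^{-(\lambda,\alpha_i)}F_iK_\lambda$. Give the algebra generated by these elements its usual coproduct
$$\Delta K_\lambda=K_\lambda\otimes K_\lambda,\qquad \Delta F_i=1\otimes F_i+F_i\otimes K_{-\alpha_i}.$$
Expanding the coproduct of a word gives exactly the coefficients $\xi^{w_J}f(t)$ of (4). The remaining term of (4) is the twist in the product. So a slide acts by
$$x\otimes x'\longmapsto x_{(1)}\otimes x_{(2)}x',\tag{7}$$
where $c,a$ are read from $\bar u$ and $b$ from $u+1$.

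Reading an arc from its other end is an anti-automorphism. Checking on the generators shows that it is
$$x\longmapsto\omega(x_{(1)})S(x_{(2)}),\qquad \omega(K_\lambda)=\xi^{-2\operatorname{ht}\lambda},\quad\omega(F_i)=0.\tag{8}$$
Let $H$ be the quotient by the relations $K_{p\lambda}=1$. It is the Borel subalgebra of $\mathfrak u$, and $\omega$ is its pivotal character.

### 6.2. The two handlebodies

Take a basis of $g$ consecutive handles, each with arcs $\gamma_r=\{1,3\}$ and $\delta_r=\{2,4\}$ in local numbering. Read all arcs from their lower ends. Let $\alpha$ be given by the $\gamma_r$, and $\beta$ by the $\delta_r$. This is a splitting of $S^3$.

The class of $X_\beta$ is $v=(1\otimes\tilde I)^{\otimes g}$, where $\tilde I=\sum_tf(t)[I;\nu-t,t]$. The product formula gives
$$x\tilde I=\omega(x)\tilde I.\tag{9}$$
Let $\int$ be the coefficient of $[I;\nu,0]$, and put $v^*=(\omega\otimes\int)^{\otimes g}$.

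**Lemma 6.1.** *If $Y$ is the integral homology sphere given by $\alpha$ and $\varphi(\beta)$, then $\chi_{\xi^{-1}}(\mathcal H(Y))\doteq v^*(\varphi v)$. The right side may be computed in $H^{\otimes2g}$, with $t$ running over $Q/pQ$.*

*Proof.* We first determine the values $X_\alpha(h)$. The weight that crosses from one handle to the next depends only on $h$.

Suppose that some handle receives a strand from below, and let $r$ be the highest one. Filter $X_\alpha$ by the positions of the other loops. No strand leaves $\gamma_r$ at its upper end. So we may cut the normal monomials just after the incoming strands have entered $\gamma_r$. This writes each graded piece as a tensor product with a value as in Lemma 5.2, having a strand on $\gamma_r$. Hence $X_\alpha(h)\simeq0$.

If no strand changes handles, the same lemma shows that $X_\alpha(h)\simeq0$ unless all $\gamma_r$ are empty. In the remaining case all strands take the route $(2,3)$. On each handle we then have $h=(\lambda,\nu,-\lambda,0)$, with $\lambda=\nu-t$. The value is $\mathbf I$, with shift $q(t)+(\nu,\lambda)=q(-\lambda)+\text{const}$.

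The blocks of $\varphi X_\beta$ at these vectors are sums of shifts of $\mathbf I^{\boxtimes g}$. So the Euler characteristic at $\xi^{-1}$ is obtained by applying, on each handle, the functional
$$[1;\lambda,-\lambda]\otimes[I;\nu,0]\longmapsto f(-\lambda)^{-1}.$$
Since $f(\lambda)/f(-\lambda)=\omega(K_\lambda)$, this functional is $\omega\otimes\int$.

The lattices of $\alpha$ and $\varphi(\beta)$ are complementary, both over $\mathbb Z$ and modulo $p$. So the same translates contribute to the sums over $Q$ and over $Q/pQ$. ∎

### 6.3. Skein theory

Let $\mathbf S$ be the stated skein space of planar graphs in $\Sigma$. The edges are labeled by $H$-comodules, and the endpoints lie on $\partial\Sigma\setminus z$ and carry vectors or covectors. Pushing a graph onto the arcs of a basis and taking matrix coefficients identifies $\mathbf S$ with $H^{\otimes 2g}$.

Cutting an edge at the boundary is the coproduct, parallel edges multiply, and reversing an edge is (8). So the change of basis is (7), and our mapping class group action is the geometric action on $\mathbf S$.

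A group of consecutive endpoints carries a coaction of $H$. By (7) and (8), the terminal end of an arc contributes $x_{(1)}\otimes x_{(2)}$, and the initial end contributes $x_{(2)}\otimes S^{-1}(x_{(1)})$. The contributions multiply from top to bottom.

**Lemma 6.2.** *On each handle, $1\otimes\tilde I$ spans a subcomodule for the ends $\{2,3,4\}$. The functional $\omega\otimes\int$ defines a quotient comodule for the ends $\{1,2,3\}$, and also for the end $\{4\}$.*

*Proof.* We have
$$\omega(x_{(2)})\,x_{(3)}K_{-\nu}S^{-1}(x_{(1)})=\omega(x)K_{-\nu}.\tag{10}$$
It suffices to check this on the generators. For $x=F_i$ the left side is $(1-\xi^{2+2N})F_iK_{-\nu}=0$.

Under $\int$, the end 2 contributes $K_{-\nu}$ and the end 4 contributes 1. So (10) gives the second claim.

Left multiplication and the coaction $x_{(2)}\otimes x_{(3)}S^{-1}(x_{(1)})$ make $H$ a module over its Drinfeld double. By (9) and (10), $\tilde I$ has the Cartan weights of a one-dimensional module. So it is killed by the commutators $[E_i,F_j]$ of the Chevalley generators of the double.

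Hence $E_i\tilde I$ is killed by all $F_j$. Only elements of top degree have this property, so $E_i\tilde I=0$. This is the first claim. ∎

We use the following standard facts. Under our hypothesis on $p$, the algebra $\mathfrak u$ is factorizable, and the double of $H$ splits as $\mathfrak u\otimes\mathbb C[Q/pQ]$. So the Drinfeld center of the category of $H$-comodules is $\operatorname{Rep}\mathfrak u\boxtimes\mathcal V$, up to reversing the braiding. Here $\mathcal V$ is pointed, with group $Q/pQ$. The pivotal structure on $\operatorname{Rep}\mathfrak u$ is unique, and the counit is the only character of $\mathfrak u$.

Let $\mathbf A$ be the internal skein algebra of $\operatorname{Rep}\mathfrak u$ on $\Sigma$, with endpoints at $z$. By [BBJ, GJS, Fa] it has these properties.

- It is a matrix algebra of size $(\dim\mathfrak u)^g$.
- The arcs $w$ of a basis give subalgebras $\mathbf A_w\cong\mathfrak u$, whose product in any order is $\mathbf A$.
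- A Dehn twist $\tau_c^{\pm1}$ acts by conjugation by an element $\Omega_c^\pm$. This is the curve $c$ with the corresponding surgery framing, colored by the integral of $\mathfrak u$.

We normalize $\Omega^\pm$ so that its value on the unknot is 1.

*Proof of Theorem 1.3.* The algebra $\mathbf A$ acts on $\mathbf S$ by laying a graph on top of a planar graph.

(1) *The vectors.* An edge passing over a group of endpoints acts through their coaction. An edge parallel to an arc multiplies its label. By Lemma 6.2 and (9), the algebras $\mathbf A_{\delta_r}$ preserve the line of $v$. Since $\omega$ is a character, the algebras $\mathbf A_{\gamma_r}$ likewise preserve the line of $v^*$. Both must act on these lines by the counit.

These conditions determine the functional $x\mapsto v^*(xv)/v^*(v)$ on $\mathbf A$. Evaluation of ribbon graphs in $S^3\supset\Sigma\times[0,1]$ satisfies the same conditions, since the $\delta_r$ and $\gamma_r$ bound disks below and above. So the two functionals agree.

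(2) *Separating twists.* The commutant of $\mathbf A$ in $\operatorname{End}\mathbf S$ is a matrix algebra of dimension $|H_1(\Sigma;Q/pQ)|$. Loops labeled by $\mathcal V$ give a basis of it, since they translate $h$ by distinct classes. The mapping class group permutes the lines of this basis through its action on homology.

Let $c$ be separating. The operator $(\Omega^\pm_c)^{-1}\tau_c^{\pm1}$ lies in the commutant, and conjugation by it fixes each of these lines. So it is proportional to a basis element. It also commutes with a mapping class that preserves $c$ and acts by $-1$ on homology. Since $p$ is odd, it is a scalar.

This scalar depends only on the genus of $c$ and on the sign. Choose $c$ to bound disks in both handlebodies. Then $v^*(\tau_c^{\pm1}v)\doteq1\doteq v^*(v)$, by Lemma 6.1 and $\mathcal H(S^3)=\Bbbk$. By (1), the scalar is $\doteq1$.

(3) *Surgery.* By Morita [Mo], every integral homology sphere is given by $\alpha$ and $\varphi(\beta)$, where $\varphi=\prod\tau_{c_k}^{\pm1}$ is a product of separating twists. So $Y$ is surgery on the curves $c_k$, stacked in $\Sigma\times[0,1]\subset S^3$. The linking matrix is diagonal, with entries $\pm1$.

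By (1) and (2), $v^*(\varphi v)$ agrees up to $\pm\xi^a$ with the evaluation of $\prod\Omega^\pm_{c_k}$ in $S^3$. This evaluation is the Hennings invariant of $Y$. Lemma 6.1 completes the proof. ∎

## References

- [ADLSZ] M. Aganagic, I. Danilenko, Y. Li, V. Shende, P. Zhou, *Quiver Hecke algebras from Floer homology in Coulomb branches*, arXiv:2406.04258.
- [Ag] M. Aganagic, *Knot categorification from mirror symmetry, Part III: String theory origin*, arXiv:2611.38377.
- [An] A. Andreev, *Homological topological quantum field theories*, arXiv:2607.09601.
- [BBJ] D. Ben-Zvi, A. Brochier, D. Jordan, *Integrating quantum groups over surfaces*, J. Topol. 11 (2018).
- [Be] A. J. Bene, *A chord diagrammatic presentation of the mapping class group of a once bordered surface*, Geom. Dedicata 144 (2010).
- [BKM] J. Brundan, A. Kleshchev, P. McNamara, *Homological properties of finite type Khovanov–Lauda–Rouquier algebras*, Duke Math. J. 163 (2014).
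- [CDGS] W. Cheong, A. Doser, M. Gray, S. Sawin, *Relationship of the Hennings and Chern–Simons invariants for higher rank quantum groups*, arXiv:1701.01423.
- [CF] L. Crane, I. Frenkel, *Four-dimensional topological quantum field theory, Hopf categories, and the canonical bases*, J. Math. Phys. 35 (1994).
- [CKS] Q. Chen, S. Kuppum, P. Srinivasan, *On the relation between the WRT invariant and the Hennings invariant*, arXiv:0709.2318.
- [CR] J. Chuang, R. Rouquier, *Perverse equivalences*, preprint.
- [DM] M. De Renzi, J. Martel, *Homological construction of quantum representations of mapping class groups*, arXiv:2212.10940.
- [Fa] M. Faitg, *Mapping class groups, skein algebras and combinatorial quantization*, arXiv:1910.04110.
- [GJS] S. Gunningham, D. Jordan, P. Safronov, *The finiteness conjecture for skein modules*, Invent. Math. 232 (2023).
- [He] M. Hennings, *Invariants of links and 3-manifolds obtained from Hopf algebras*, J. London Math. Soc. 54 (1996).
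- [Kh] M. Khovanov, *How to categorify one-half of quantum gl(1|2)*, arXiv:1007.3517.
- [KL] M. Khovanov, A. Lauda, *A diagrammatic approach to categorification of quantum groups I*, Represent. Theory 13 (2009).
- [Kl] A. Kleshchev, *Affine highest weight categories and affine quasihereditary algebras*, Proc. London Math. Soc. 110 (2015).
- [KQ] M. Khovanov, Y. Qi, *An approach to categorification of some small quantum groups*, Quantum Topol. 6 (2015).
- [KR] M. Khovanov, L. Rozansky, *Matrix factorizations and link homology*, Fund. Math. 199 (2008).
- [Ku] G. Kuperberg, *Noninvolutory Hopf algebras and 3-manifold invariants*, Duke Math. J. 84 (1996).
- [LOT] R. Lipshitz, P. Ozsváth, D. Thurston, *Bordered Heegaard Floer homology*, Mem. Amer. Math. Soc. 254 (2018).
- [LV] A. Lauda, M. Vazirani, *Crystals from categorified quantum groups*, Adv. Math. 228 (2011).
- [Mo] S. Morita, *Casson's invariant for homology 3-spheres and characteristic classes of surface bundles I*, Topology 28 (1989).
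- [MR] A. Manion, R. Rouquier, *Higher representations and cornered Heegaard Floer homology*, arXiv:2009.09627.
- [MV] C. Meusburger, T. Voß, *Mapping class group actions from Hopf monoids and ribbon graphs*, Quantum Topol. 12 (2021).
- [OS] P. Ozsváth, Z. Szabó, *Holomorphic disks and topological invariants for closed three-manifolds*, Ann. of Math. 159 (2004).
- [Rou] R. Rouquier, *2-Kac–Moody algebras*, arXiv:0812.5023.
- [RT] N. Reshetikhin, V. Turaev, *Invariants of 3-manifolds via link polynomials and quantum groups*, Invent. Math. 103 (1991).
- [SZ] V. Shende, P. Zhou, *Topological algebra of symplectic geometry of symmetric powers*, arXiv:2604.01208.
- [Ti] Y. Tian, *A categorification of $\mathbf U_T(\mathfrak{sl}(1|1))$ and its tensor product representations*, arXiv:1301.3986.
- [We] B. Webster, *Knot invariants and higher representation theory*, Mem. Amer. Math. Soc. 250 (2017).
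- [Wi] E. Witten, *Quantum field theory and the Jones polynomial*, Comm. Math. Phys. 121 (1989).
- [Wu] H. Wu, *A colored sl(N) homology for links in $S^3$*, Dissertationes Math. 499 (2014).
- [Za] R. Zarev, *Bordered Floer homology for sutured manifolds*, arXiv:0908.1106.
- [Zh] B. Zhan, *Combinatorial proofs in bordered Heegaard Floer homology*, Algebr. Geom. Topol. 16 (2016).
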